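\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The regularity of horospherical foliations in weakly quarter-pinched curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of dimension $n\geq 3$ with sectional curvature $-4\leq K\leq -1$. If the pinching is strict, the horospherical foliations of $M$ are $C^1$ by a theorem of Hirsch and Pugh. We show that this theorem fails at the endpoint, and we determine the regularity which replaces it. We prove that the stable and unstable bundles of the geodesic flow always have modulus of continuity $\delta\sqrt{\log(1/\delta)}$, improving the known bound $\delta\log(1/\delta)$, and that they are of Sobolev class $W^{1,s}$ for every $s<\infty$. In every dimension $n\geq 3$ we construct smooth examples showing that no smaller modulus holds in general. In these examples the stable bundle is not Lipschitz and the horospherical foliations admit no $C^1$ atlas.
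\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow $\varphi_t$ of a closed negatively curved manifold $M$ is an Anosov flow on the unit tangent bundle $SM$. Its stable and unstable bundles $E^s$ and $E^u$ are tangent to the two \emph{horospherical foliations}, whose leaves are the unit normal fields of horospheres. The leaves are smooth, but in general the bundles are only H\"older continuous \cite{An}.

We call $M$ \emph{weakly $\frac14$-pinched} if, after rescaling, its sectional curvature satisfies $-4\leq K\leq -1$, and \emph{strictly $\frac14$-pinched} if one can arrange $-4<K\leq -1$. In 1975 Hirsch--Pugh \cite{HP} proved that $E^s$ and $E^u$ are $C^1$ if $M$ is a surface or is strictly $\frac14$-pinched. The standard examples which are weakly but not strictly pinched are the locally symmetric spaces of non-constant curvature, and for them the two bundles are even real analytic. For a general weakly $\frac14$-pinched metric, Hasselblatt's bunching estimates \cite{H1,H2} (see also \cite{HW}) give the modulus of continuity $\delta\log(1/\delta)$. To our knowledge, it has remained open whether the bundles are $C^1$, or at least Lipschitz, in this case.

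In this paper we answer both questions negatively and find the optimal modulus. We measure regularity as follows.

\begin{definition}
A \emph{modulus} is an increasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(\delta)/\delta$ is non-increasing. A continuous section $\sigma$ of a smooth bundle over a closed manifold \emph{has modulus $\omega$} if there is $C>0$ such that
$$d(\sigma(p),\sigma(p'))\leq C\,\omega(d(p,p'))$$
for all distinct points $p,p'$ which are sufficiently close.
\end{definition}

A modulus satisfies $\omega(\lambda\delta)\leq\lambda\omega(\delta)$ for $\lambda\geq1$, so the definition does not depend on the Riemannian distances used. A subbundle is regarded as a section of a Grassmann bundle. Throughout, metrics are $C^\infty$, the manifold $M$ is closed and connected of dimension $n\geq 3$, and
$$\omega_0(\delta):=\delta\sqrt{\log(e+1/\delta)}.$$

Our first result removes half of the logarithm from the known bound.

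\begin{theorem}\label{upper}
If $M$ is weakly $\frac14$-pinched, then $E^s$ and $E^u$ have modulus $\omega_0$.
\end{theorem}

The same estimate shows that differentiability can fail only on a null set.

\begin{theorem}\label{sobolev}
If $M$ is weakly $\frac14$-pinched, then $E^s$ and $E^u$ are of class $W^{1,s}$ for every $s<\infty$. In particular, they are differentiable almost everywhere.
\end{theorem}

\subsection{Stable bundles which are not Lipschitz}
Theorem \ref{upper} is optimal in every dimension.

\begin{theorem}\label{sharp}
Let $n\geq3$ and let $\omega$ be a modulus with $\omega(\delta)/\omega_0(\delta)\to0$ as $\delta\to0$. There is a closed Riemannian $n$-manifold with $-4\leq K\leq -1$ for which neither $E^s$ nor $E^u$ has modulus $\omega$. In particular, the stable bundle of a weakly $\frac14$-pinched manifold need not be Lipschitz.
\end{theorem}

The square root has the following explanation. The derivative of $E^s$ is formally an integral along a geodesic, and at pinching $\frac14$ the exponential factors in the integrand can cancel exactly. Suppose that the relevant curvature stays at distance about $a^2$ from its maximum $-1$. Then its gradient is $O(a)$, and the cancellation persists for a time $T\approx a^{-2}$. This gives a derivative of size at most $\sqrt T$ at the scale $\delta=e^{-2T}$. Our examples realize this size along a sequence of closed geodesics in a totally geodesic surface of curvature $-4$.

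\subsection{Holonomy maps}
A foliation may have a $C^1$ atlas although its tangent bundle is not $C^1$, so one could still hope for this weaker form of the Hirsch--Pugh theorem. For points $x,y$ of the universal cover $\widetilde M$, let
$$h_{x,y}:S_x\widetilde M\to S_y\widetilde M$$
send a unit vector to the one with the same endpoint at infinity. These are the holonomy maps of the weak stable foliation, and also the transition maps between the visual charts of the sphere at infinity. The weaker form fails as well.

\begin{theorem}\label{holonomy}
The manifolds in Theorem \ref{sharp} can be chosen so that
$$\sup\big\{\operatorname{Lip}(h_{x,y}) : x,y\in\widetilde M,\ d(x,y)\leq1\big\}=\infty.$$
For these manifolds none of the strong or weak, stable or unstable foliations admits a $C^1$ foliation atlas.
\end{theorem}

\subsection{Related results}
Negatively curved metrics whose invariant bundles have low regularity were constructed by Hasselblatt \cite{H1} and Hasselblatt--Wilkinson \cite{HW}. These constructions are perturbative and do not preserve the closed condition $-4\leq K\leq-1$. Regularity under pointwise pinching was studied by Hasselblatt \cite{H3} and Guedes Bonthonneau \cite{GB}. The endpoint matters in rigidity theory. For instance, Connell--Nguyen--Spatzier \cite{CNS} need a separate argument for weak $\frac14$-pinching in their hyperbolic rank rigidity theorem, because $C^1$ holonomy is not available there.

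The proof of Theorem \ref{upper} exploits the fact that the curvature has small gradient where it is close to its maximum. Estimates in a similar spirit were used by Gerber--Wilkinson \cite{GW} for nonpositively curved surfaces. Our examples start by changing the warping function in a wide collar of a hyperbolic manifold, a technique which goes back to Gromov--Thurston \cite{GT}.

\section{Background}

In Sections 2--5 we assume that $-4\leq K\leq-1$. The letters $C$ and $c$ denote positive constants which may change from line to line. The sign of the curvature tensor is fixed by $K(v,w)=\ip{R(w,v)v}{w}$ for orthonormal $v,w$. The flip $v\mapsto-v$ exchanges stable and unstable objects, so we only consider the stable ones.

\subsection{The frame flow}
Let $FM$ be the compact manifold of orthonormal frames $p=(v,e_1,\ldots,e_{n-1})$, with its natural Riemannian metric. The frame flow $\Phi_t$ acts by parallel transport along the geodesic $c_v$ with initial vector $v$. Define smooth functions from $FM$ to the symmetric matrices of size $n-1$ by
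$$\cR(p)_{ij}:=-\ip{R(e_i,v)v}{e_j},\qquad W:=\cR-I.$$
The pinching gives $I\leq\cR\leq4I$, and in particular $W\geq0$.

\begin{lemma}\label{frame}
We have $\|D\Phi_t\|\leq Ce^{2t}$ for every $t\geq0$.
\end{lemma}

\begin{proof}
Let $p_s$ be a curve of frames. The vector $\partial_s\Phi_t(p_s)$ is described by the Jacobi field $Y$ of the variation, its derivative $Y'$, and the numbers $\Omega_{ij}=\ip{\nabla_se_i}{e_j}$. Since $|Y''|\leq4|Y|$, the function $N=4|Y|^2+|Y'|^2$ satisfies
$$N'\leq16|Y||Y'|\leq4N.$$
Hence $Y$ and $Y'$ grow at most like $e^{2t}$. The $e_i$ are parallel in $t$, so $|\Omega_{ij}'|=|\ip{R(\dot c_v,Y)e_i}{e_j}|\leq C|Y|$. Integrating gives the same bound for $\Omega$.
\end{proof}

\subsection{The Riccati equation}
We refer to \cite{HI,HP} for the following facts. For $v\in SM$ and $w\perp v$ there is a unique Jacobi field $J\perp\dot c_v$ with $J(0)=w$ which is bounded for $t\geq0$. It satisfies $J'(0)=-U(v)w$, where $U(v)$ is symmetric, depends continuously on $v$, and obeys $I\leq U(v)\leq2I$. In horizontal and vertical coordinates,
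$$E^s(v)=\{(w,-U(v)w):w\perp v\}.$$
Thus $E^s$ and $U$ have the same regularity. We write $U(p)$ for the matrix of $U(v)$ in the frame $p$. Along an orbit of $\Phi_t$ it solves
\begin{equation}\label{riccati}
U'=U^2-\cR.
\end{equation}

By the comparison theorem \cite{EH}, a symmetric solution of \eqref{riccati} which lies between $I$ and $2I$ at time $T$ exists and satisfies the same bounds at all earlier times. For such a solution, $J'=-UJ$ implies
\begin{equation}\label{decay}
|J(t)|\leq e^{-(t-s)}|J(s)|\qquad(s\leq t).
\end{equation}

\begin{lemma}\label{identities}
\textup{(i)} For $i=1,2$, let $U_i$ be a symmetric solution of $U_i'=U_i^2-\cR_i$ and let $J_i'=-U_iJ_i$. Then
$$\frac{d}{dt}\ip{(U_1-U_2)J_1}{J_2}=-\ip{(\cR_1-\cR_2)J_1}{J_2}.$$
\textup{(ii)} Let $U$ be a symmetric solution of \eqref{riccati} and let $J'=-UJ$. Put $V:=U-I$ and $Z:=e^tJ$. Then $Z'=-VZ$ and
$$\frac{d}{dt}\ip{UZ}{Z}=e^{2t}\frac{d}{dt}\big(e^{-2t}\ip{VZ}{Z}\big)=-|VZ|^2-\ip{WZ}{Z}.$$
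\end{lemma}

\begin{proof}
The derivative of $\ip{U_1J_1}{J_2}$ is $-\ip{\cR_1J_1}{J_2}-\ip{U_1J_1}{U_2J_2}$. Exchanging the indices and subtracting gives (i). For (ii), we have $V'=V^2+2V-W$, and therefore
$$\frac{d}{dt}\ip{VZ}{Z}=2\ip{VZ}{Z}-|VZ|^2-\ip{WZ}{Z},\qquad \frac{d}{dt}|Z|^2=-2\ip{VZ}{Z}.$$
Both identities follow.
\end{proof}

For $T\geq0$, let $U_T(p)$ be the value at time $0$ of the solution of \eqref{riccati} along $\Phi_tp$ which equals $I$ at time $T$. The value of this solution at time $t$ is $U_{T-t}(\Phi_tp)$. The function $U_T$ is smooth on $FM$. Lemma \ref{identities} (i) and \eqref{decay} give
\begin{equation}\label{approx}
\|U-U_T\|\leq e^{-2T}.
\end{equation}

\subsection{Busemann functions}
For $v\in S\widetilde M$, let $b_v$ be a Busemann function centered at $c_v(+\infty)$ and put $X_v:=-\nabla b_v$. If $v$ is based at $x$, then $X_v(y)=h_{x,y}(v)$. By the stable manifold theorem \cite{HPS}, $b_v$ is smooth and $\nabla^3b_v$ is bounded independently of $v$.

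We denote by $A(v)$ and $B(v)$ the values of $\nabla^2b_v$ and $\nabla^3b_v$ at the footpoint of $v$. As an endomorphism, $A(v)$ equals $U(v)$ on $v^\perp$ and vanishes on $v$.

\subsection{Hyperbolic rank and large deviations}
The next two results are needed only for Theorem \ref{sobolev}.

\begin{theorem}[Hamenst\"adt \cite{Ham}]\label{rank}
Let $M$ be a closed manifold with $K\leq-1$. Suppose that every geodesic carries a parallel unit normal field which spans a plane of curvature $-1$ with its tangent at all times. Then $M$ is locally symmetric.
\end{theorem}

\begin{theorem}[Kifer \cite{Ki}]\label{ld}
Let $M$ be closed and negatively curved, and let $m$ be the Liouville probability measure on $SM$. For every continuous $f:SM\to\mathbb R$ and $\varepsilon>0$ there are $C,c>0$ such that, for all $t>0$,
$$m\Big\{v:\Big|\frac1t\int_0^tf(\varphi_\tau v)\,d\tau-\int f\,dm\Big|\geq\varepsilon\Big\}\leq Ce^{-ct}.$$
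\end{theorem}

\section{Two lemmata}

We first recall an elementary inequality, usually attributed to Glaeser \cite{Gl}.

\begin{lemma}\label{glaeser}
Let $f\geq0$ be a $C^2$ function on a closed Riemannian manifold, with $\|\nabla^2f\|\leq\Lambda$. Then $|df|^2\leq2\Lambda f$, and $\sqrt f$ is $\sqrt{\Lambda/2}$-Lipschitz.
\end{lemma}

\begin{proof}
Along the geodesic with unit initial vector $\xi$ at $x$, Taylor's formula gives $0\leq f(x)+s\,df(\xi)+\Lambda s^2/2$ for all $s\in\mathbb R$. The discriminant is therefore nonpositive. For the second assertion, apply the first to $f+\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

The following estimate is the main ingredient of Theorems \ref{upper} and \ref{sobolev}.

\begin{lemma}\label{main}
Let $p\in FM$, $T>0$, and let $z\in\mathbb R^{n-1}$ and $\xi\in T_pFM$ be unit vectors. Let $J$ solve $J'=-U_{T-t}(\Phi_tp)J$ with $J(0)=z$, and put $Z:=e^tJ$. Then
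$$\big|\ip{dU_T(\xi)z}{z}\big|^2\leq C\int_0^T|Z(t)|^2\,dt\leq CT,$$
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Let $p_s$ be a curve through $p$ tangent to $\xi$. Apply Lemma \ref{identities} (i) to the solutions defining $U_T(p_s)$ and $U_T(p)$, which agree at time $T$. Dividing by $s$ and letting $s\to0$, we obtain
\begin{equation}\label{derivative}
\ip{dU_T(\xi)z}{z}=\int_0^T\ip{dW(D\Phi_t\xi)J(t)}{J(t)}\,dt.
\end{equation}

For a fixed vector $y\in\mathbb R^{n-1}$, the function $\ip{Wy}{y}$ on $FM$ is nonnegative and its Hessian is bounded by $C|y|^2$. By Lemma \ref{glaeser},
$$|\ip{dW(\xi')y}{y}|\leq C|\xi'|\,|y|\,\ip{Wy}{y}^{1/2}$$
for every tangent vector $\xi'$ of $FM$. By Lemma \ref{frame}, the absolute value of the integrand in \eqref{derivative} is thus at most
$$Ce^{2t}|J|\,\ip{WJ}{J}^{1/2}=C|Z|\,\ip{WZ}{Z}^{1/2}.$$
On the other hand, Lemma \ref{identities} (ii) gives
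$$\int_0^T\ip{WZ}{Z}\,dt\leq\ip{U_T(p)z}{z}\leq2.$$
The first inequality of the lemma now follows from the Cauchy--Schwarz inequality. The second holds because $|Z|\leq1$ by \eqref{decay}.
\end{proof}

\section{Proofs of Theorems \ref{upper} and \ref{sobolev}}

\begin{proof}[Proof of Theorem \ref{upper}]
The matrix $dU_T(\xi)$ is symmetric, so Lemma \ref{main} gives $\|dU_T\|\leq C\sqrt T$. Let $p,p'\in FM$ be at distance $\delta\leq1$. By \eqref{approx},
$$\|U(p)-U(p')\|\leq C\delta\sqrt T+2e^{-2T}.$$
For $T=\log(e+1/\delta)$ the right hand side is at most $C\omega_0(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Suppose first that $1$ is an eigenvalue of $U(v)$ for every $v\in SM$. Apply Lemma \ref{identities} (ii) with $Z(0)$ a corresponding unit eigenvector. The function $e^{-2t}\ip{VZ}{Z}$ is nonnegative, non-increasing and zero at $t=0$. Hence $Z'=0$ and $\ip{WZ}{Z}=0$ for $t\geq0$. In other words, every geodesic ray carries a parallel unit normal field of curvature $-1$. Applying this to $\varphi_{-\tau}v$ and passing to a limit as $\tau\to\infty$, we obtain such a field along the whole geodesic $c_v$. By Theorem \ref{rank}, $M$ is locally symmetric. Then $U=\sqrt{\cR}$ is smooth.

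Otherwise, there are $\eta>0$ and a nonempty open set $O\subset SM$ on which $U\geq(1+2\eta)I$. By \eqref{approx}, there is $T_0$ such that $U_T\geq(1+\eta)I$ over $O$ for all $T\geq T_0$. Choose a nonzero continuous function $f:SM\to[0,1]$ supported in $O$. In the notation of Lemma \ref{main}, with $p$ a frame over $v$, we have
$$\frac{d}{dt}|Z|^2\leq-2\eta f(\varphi_tv)|Z|^2\qquad(0\leq t\leq T-T_0),$$
and $|Z|$ is non-increasing on all of $[0,T]$. Lemma \ref{main} therefore gives, uniformly in $T$,
$$\|dU_T(p)\|^2\leq C\int_0^\infty\exp\Big(-2\eta\int_0^tf(\varphi_\tau v)\,d\tau\Big)dt.$$

Fix $1\leq s<\infty$. By Theorem \ref{ld}, the $L^s(m)$ norm of the integrand decays exponentially in $t$. By Minkowski's inequality, the right hand side belongs to $L^s(m)$. Thus the functions $U_T$ are bounded in $W^{1,2s}(FM)$, and their uniform limit $U$ lies in this space. Finally, a Sobolev function whose exponent exceeds the dimension is differentiable almost everywhere.
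\end{proof}

\section{A consequence of Lipschitz holonomy}

In this section we show that Lipschitz holonomy forces a modulus smaller than $\omega_0$ along the fibers of $SM$. This will let us deduce Theorem \ref{holonomy} from the construction for Theorem \ref{sharp}.

\begin{lemma}\label{third}
The tensor $B$ has modulus $\omega_0$ on $SM$.
\end{lemma}

\begin{proof}
Fix a Busemann function $b$ and write $X=-\nabla b$ and $A=-\nabla X$. Then $B(u_1,u_2,u_3)=\ip{(\nabla_{u_1}A)u_2}{u_3}$ is symmetric in its last two arguments. With $\cR_X:=-R(\cdot,X)X$, the Riccati equation and the identity $AX=0$ give
\begin{equation}\label{radial}
\nabla_XA=A^2-\cR_X,\qquad(\nabla_uA)X=A^2u.
\end{equation}
By Theorem \ref{upper}, the components of $B$ in which some argument is $X$ therefore have modulus $\omega_0$.

Let $J_1,J_2,J_3\perp X$ be solutions of $J_i'=-AJ_i$ along a flow line of $X$, with $|J_i(0)|=1$. They are invariant under the flow of $X$. Differentiating the first equation of \eqref{radial} in the direction $J_1$ and commuting derivatives, we find
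$$\frac{d}{dt}B(J_1,J_2,J_3)=-Q(J_1,J_2,J_3),$$
where
\begin{align*}
Q(u_1,u_2,u_3)&=\big\langle\big(\nabla_{u_1}\cR_X-[R(X,u_1),A]\big)u_2,u_3\big\rangle,\\
\nabla_u\cR_X&=-(\nabla_uR)(\cdot,X)X+R(\cdot,Au)X+R(\cdot,X)Au.
\end{align*}
The tensor $Q$ is a smooth function of $X$ and $A$, so it is bounded and has modulus $\omega_0$ on $SM$. Since $B$ is bounded and $|J_i(t)|\leq e^{-t}$,
\begin{equation}\label{Bintegral}
B(J_1,J_2,J_3)\big|_{t=0}=\int_0^\infty Q(J_1,J_2,J_3)\,dt.
\end{equation}

We compare \eqref{Bintegral} in two frames $p,p'$ at distance $\delta$, using the same initial coordinates for the fields. By Lemma \ref{frame}, the values of $U$ and of $Q$ at $\Phi_tp$ and $\Phi_tp'$ differ by at most $Ce^{2t}\omega_0(\delta)$. By variation of constants and \eqref{decay}, the two versions of $J_i(t)$ differ by at most
$$C\int_0^te^{-(t-s)}e^{2s}\omega_0(\delta)e^{-s}\,ds\leq Ce^t\omega_0(\delta).$$
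Hence the two integrands differ by at most $Ce^{-t}\omega_0(\delta)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{interpolation}
Suppose that the maps $h_{x,y}$ with $d(x,y)\leq1$ are uniformly Lipschitz. If $v,w$ are unit vectors at the same point and at angle $\delta>0$, then
$$\|A(v)-A(w)\|\leq C\omega_1(\delta),\qquad\text{where }\ \omega_1(\delta):=\delta\big(\log(e+1/\delta)\big)^{1/4}.$$
\end{proposition}

\begin{proof}
Let $\sigma$ be a unit speed geodesic of $\widetilde M$ starting at the common footpoint, and put
$$F(r):=\frac{d}{dr}(b_v-b_w)(\sigma(r)),\qquad0\leq r\leq1.$$
By assumption, $|X_v-X_w|\leq C\delta$ along $\sigma([0,1])$. Hence $|F|\leq C\delta$, and $|F''|\leq C\omega_0(\delta)$ by Lemma \ref{third}. Taylor's formula gives
$$\big|\ip{(A(v)-A(w))\dot\sigma(0)}{\dot\sigma(0)}\big|=|F'(0)|\leq C\Big(\frac{\delta}{r}+r\,\omega_0(\delta)\Big)$$
for $0<r\leq1$. Take $r=(\log(e+1/\delta))^{-1/4}$.
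\end{proof}

\section{Weakly quarter-pinched metrics without a Lipschitz splitting}

We now prove Theorems \ref{sharp} and \ref{holonomy}. We start from a hyperbolic manifold obtained by a standard congruence argument (compare \cite{Mi,GT}).

\begin{lemma}\label{collar}
For every $n\geq3$ there is a closed $n$-manifold $M_0$ of constant curvature $-2$ with closed embedded totally geodesic submanifolds $S\subset\Sigma$, where $S$ is an oriented surface and $\Sigma$ is a hypersurface with an embedded normal collar $\Sigma\times(-1,1)$.
\end{lemma}

\begin{proof}
Consider the form $-\sqrt2x_0^2+x_1^2+\cdots+x_n^2$ in the basis $e_0,\ldots,e_n$. Let $\Gamma$ be the group of matrices over $\mathbb Z[\sqrt2]$ which lie in the identity component of its orthogonal group and are congruent to $I$ modulo $5$. This group is torsion free. The Galois conjugate form is definite, so $\Gamma$ is a cocompact lattice \cite{BHC}. For the same reason, the stabilizers in $\Gamma$ of the hyperplanes $P_i=\{x_i=0\}\subset\mathbb H^n$, $i\geq1$, and of the plane $P=P_3\cap\cdots\cap P_n$ act cocompactly on them.

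Suppose that $\gamma\in\Gamma$ and $d(P_i,\gamma P_i)\leq3$. The entry $a=\gamma_{ii}$ is the inner product of $\gamma e_i$ and $e_i$, so $|a|\leq\cosh3$. Its Galois conjugate satisfies $|\bar a|\leq1$. The integer $(a-1)(\bar a-1)$ is divisible by $25$ and has absolute value at most $2(1+\cosh3)<25$. Hence $\bar a=1$. Since the conjugate form is definite, $\bar\gamma e_i=e_i$, and so $\gamma e_i=e_i$.

Taking $i=n$, we see that $P_n$ projects to an embedded hypersurface $\Sigma\subset\Gamma\backslash\mathbb H^n$ with a product collar of half-width $3/2$. Moreover, if $\gamma P$ meets $P$, then $\gamma$ fixes $e_3,\ldots,e_n$, so it preserves $P$ and its orientation. Thus $P$ projects to an embedded oriented surface $S\subset\Sigma$. It remains to divide all lengths by $\sqrt2$.
\end{proof}

We also need closed geodesics along which the curvature can be modified independently.

\begin{lemma}\label{geodesics}
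A closed oriented hyperbolic surface contains simple closed geodesics $\gamma_1,\gamma_2,\ldots$ such that no $\gamma_k$ lies in the closure of $\bigcup_{j\neq k}\gamma_j$.
\end{lemma}

\begin{proof}
The space of geodesic laminations is compact in the Hausdorff topology, and a geodesic contained in a lamination is one of its leaves \cite[Ch.~3]{CB}. Choose distinct simple closed geodesics $\gamma_k$ converging to a lamination $\lambda$. Since $\lambda$ has finitely many closed leaves, we may assume that no $\gamma_k$ is a leaf. Then $\gamma_k\smallsetminus\lambda$ contains an arc, and this arc meets $\bigcup_{j\neq k}\gamma_j$ in a countable set. Hence $\gamma_k$ is not contained in the closed set $\lambda\cup\bigcup_{j\neq k}\gamma_j$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{sharp} and \ref{holonomy}]
Replacing $\omega$ by $\max\{\omega,\omega_1\}$, we may assume that $\omega\geq\omega_1$. Let $S\subset\Sigma\subset M_0$ be as in Lemma \ref{collar}. Let $g_\Sigma$ be one half of the induced metric on $\Sigma$, so that $g_\Sigma$ has curvature $-4$. The metric of $M_0$ in the collar is
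$$d\rho^2+2\cosh^2(\sqrt2\rho)\,g_\Sigma,\qquad|\rho|<1.$$

\medskip
\noindent\emph{Construction of the metrics $g_q$.}
Choose a smooth non-increasing function $\kappa:[1,\infty)\to[0,1]$ which vanishes on $[5,\infty)$ and satisfies
$$\kappa(1)=1,\qquad\kappa'(1)<0,\qquad\int_1^\infty\kappa=2.$$
Put $G(s):=2s+\int_s^\infty\kappa$. Then $G(1)=4$ and $G'=2-\kappa\in[1,2]$. Let $\psi$ be the even function defined by
$$\psi''=G'(\psi^2)\psi,\qquad\psi(0)=1,\qquad\psi'(0)=0.$$
It satisfies $(\psi')^2=G(\psi^2)-4$ and $\cosh r\leq\psi(r)\leq\cosh(\sqrt2r)$.

Consider the metric $dr^2+\psi(r)^2g_\Sigma$ and the splitting of bivectors
\begin{equation}\label{splitting}
(\partial_r\wedge T\Sigma)\oplus\Lambda^2T\Sigma.
\end{equation}
The curvature operator acts on the two summands by the scalars $-k_1$ and $-k_2$, where
$$k_1=\frac{\psi''}{\psi}=2-\kappa(\psi^2),\qquad k_2=\frac{4+(\psi')^2}{\psi^2}=2+\frac{1}{\psi^2}\int_{\psi^2}^\infty\kappa.$$
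Thus $k_1\in[1,2]$ and $k_2\in[2,4]$ everywhere. Since $\psi^2\geq1+r^2$ and $\kappa'(1)<0$, there is $c_0>0$ such that
\begin{equation}\label{margin}
k_1\geq1+c_0r^2,\qquad k_2\leq4-c_0r^2\qquad(|r|\leq1).
\end{equation}

Define $r_1,\rho_1>0$ by $\psi(r_1)^2=5=2\cosh^2(\sqrt2\rho_1)$. Since $5/2<\cosh^2\sqrt2<5$, we have $\rho_1<1<r_1$. For $r\geq r_1$ we have $(\psi')^2=2\psi^2-4$, and so
$$\psi(r)=\sqrt2\cosh\big(\sqrt2(r-r_1+\rho_1)\big).$$
We may therefore replace $\Sigma\times[-\rho_1,\rho_1]\subset M_0$ by $\Sigma\times[-r_1,r_1]$ with the warped metric above. The result is a smooth closed Riemannian manifold $(M,g_0)$ with $-4\leq K\leq-1$.

Fix a smooth even function $\chi$ which is supported in $(-1,1)$ and equals $1$ near $0$. For $q\in C^\infty(\Sigma)$, define $g_q:=g_0$ outside $\Sigma\times(-1,1)$, and
$$g_q:=dr^2+\psi(r)^2e^{r^2\chi(r)q(x)}g_\Sigma\qquad\text{on }\Sigma\times(-1,1).$$
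The hypersurface $\Sigma=\{r=0\}$ is totally geodesic for $g_q$, with induced metric $g_\Sigma$.

\medskip
\noindent\emph{Claim 1. There is $\varepsilon_0>0$ such that $g_q$ satisfies $-4\leq K\leq-1$ whenever $q\geq0$ and $\|q\|_{C^2}\leq\varepsilon_0$. Moreover, $R(\partial_r,v)v=-(1+q)\partial_r$ for every unit vector $v$ tangent to $\Sigma$.}

\smallskip
Let $\varepsilon:=\|q\|_{C^2}\leq1$ and $|r|\leq1$. Write $g_q=dr^2+e^{2f}g_\Sigma$, where $f=\log\psi+\frac12r^2\chi q$. Then
$$f_r=\frac{\psi'}{\psi}+O(\varepsilon|r|),\qquad f_{rr}=(\log\psi)''+q+O(\varepsilon r^2),\qquad\frac{\psi'}{\psi}=O(|r|).$$
The level sets of $r$ have shape operator $f_rI$. We compute the negative of the curvature operator in the splitting \eqref{splitting}.

On the first summand it is the scalar
$$f_{rr}+f_r^2=k_1+q+O(\varepsilon r^2).$$
The intrinsic curvature operator of a level set is $-4\psi^{-2}I+O(\varepsilon r^2)$. By the Gauss equation, the second diagonal block is therefore
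$$(4\psi^{-2}+f_r^2)I+O(\varepsilon r^2)=k_2I+O(\varepsilon r^2).$$
By the Codazzi equation, the off-diagonal block is bounded by a constant times the derivative of $f_r$ along $\Sigma$, which is $O(\varepsilon|r|)$. Setting $r=0$ gives the second assertion of the claim.

Now consider a plane whose unit bivector has components of norms $\alpha$ and $\beta$ in \eqref{splitting}. Using \eqref{margin}, the inequalities $k_1\leq2\leq k_2$ and the assumption $q\geq0$, we obtain
\begin{align*}
-K-1&\geq(c_0-C\varepsilon)r^2\alpha^2+(1-C\varepsilon)\beta^2-C\varepsilon|r|\alpha\beta,\\
K+4&\geq(2-C\varepsilon)\alpha^2+(c_0-C\varepsilon)r^2\beta^2-C\varepsilon|r|\alpha\beta.
\end{align*}
The right hand sides are quadratic forms in $(|r|\alpha,\beta)$ and $(\alpha,|r|\beta)$ respectively. Both are positive definite for small $\varepsilon$. This proves Claim 1.

\medskip
Let $q$ be as in Claim 1 and let $v$ be a unit vector tangent to $\Sigma$. The field $\partial_r$ is parallel along $c_v$ and is an eigenvector of the Jacobi operator. Hence $U(v)\partial_r=u(v)\partial_r$ for a scalar $u(v)\in[1,2]$, and along the flow
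\begin{equation}\label{scalar}
u'=u^2-1-q(c_v(t)).
\end{equation}
Put $j_v(t):=\exp\big(-\int_0^tu(\varphi_sv)\,ds\big)\leq e^{-t}$. For two such vectors $v,w$ and any $T>0$, Lemma \ref{identities} (i) gives
\begin{equation}\label{wronskian}
u(w)-u(v)\geq\int_0^T\big(q(c_w(t))-q(c_v(t))\big)j_v(t)j_w(t)\,dt-e^{-2T}.
\end{equation}
Equation \eqref{scalar} also gives $2(u-1)\leq u'+q$. Since $1\leq u\leq2$, it follows that
\begin{equation}\label{damping}
j_v(t)\geq e^{-t}\exp\Big(-\frac12-\frac12\int_0^tq(c_v(s))\,ds\Big).
\end{equation}

\medskip
\noindent\emph{The choice of $q$.}
Let $\gamma_k\subset S$ be the geodesics from Lemma \ref{geodesics}. Let $E_k$ be a unit normal field of $\gamma_k$ in the oriented surface $S$. Choose functions $\eta_k,\beta_k\in C^\infty(\Sigma)$ with the following properties:
\begin{itemize}
\item[(a)] $\eta_k=0$ and $d\eta_k(E_k)=1$ along $\gamma_k$;
\item[(b)] $\beta_k$ vanishes on $\gamma_j$ for every $j\neq k$, but does not vanish identically on $\gamma_k$;
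\item[(c)] $\|\beta_k^2(\eta_k+a)^2\|_{C^{k+2}}\leq2^{-k}\varepsilon_0$ for every $a\in[0,1]$.
\end{itemize}
Property (a) can be arranged because $\gamma_k$ is embedded, (b) by Lemma \ref{geodesics}, and (c) by multiplying $\beta_k$ by a small constant. For any sequence $a_k\in(0,1]$, the function
$$q:=\sum_{k\geq1}\beta_k^2(\eta_k+a_k)^2$$
is smooth and satisfies the hypotheses of Claim 1.

\medskip
\noindent\emph{Claim 2. For every $k$ there are $\mu_k,a_k^*>0$, independent of the sequence $(a_j)$, with the following property. If $a_k\leq a_k^*$ and $\delta_k:=\exp(-2a_k^{-2})$, then there are unit vectors $v_k,w_k$ tangent to $S$, at the same point and at angle $\delta_k$, such that}
$$u(w_k)-u(v_k)\geq\mu_k\,\omega_0(\delta_k).$$

\smallskip
We fix $k$ and drop it from the notation. The constants below may depend on $k$, but not on the sequence $(a_j)$. Put $T:=a^{-2}$, so that $\delta=e^{-2T}$. Let $v$ be a unit vector tangent to $\gamma$. Let $\sigma_\theta$ be the geodesic with initial vector $(\cos\theta)v+(\sin\theta)E$, and put $w:=\dot\sigma_\delta(0)$.

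The surface $S$ has curvature $-4$. Hence the curve $\theta\mapsto\sigma_\theta(t)$ has speed $\frac12\sinh2t$ and acceleration of norm $\frac12\sinh2t\cosh2t$. At $\theta=0$ it points in the direction $E$. Write $\zeta:=\beta(\eta+a)$ and $\beta(t):=\beta(\sigma_0(t))$. By (a) and Taylor's formula,
\begin{align*}
\zeta(\sigma_0(t))&=a\beta(t),\\
\zeta(\sigma_\delta(t))-\zeta(\sigma_0(t))&=\tfrac12\delta\,\beta(t)\sinh2t+O\big(a\delta e^{2t}+\delta^2e^{4t}\big).
\end{align*}
We have $q\geq\zeta^2$ everywhere, and $q=\zeta^2$ on $\gamma$ by (b). The inequality $y^2-x^2\geq2x(y-x)$ therefore yields
\begin{equation}\label{gain}
q(\sigma_\delta(t))-q(\sigma_0(t))\geq a\delta\,\beta(t)^2\sinh2t-C\big(a^2\delta e^{2t}+a\delta^2e^{4t}\big).
\end{equation}

By Lemma \ref{glaeser}, the function $\sqrt q$ is Lipschitz with a constant independent of $(a_j)$. Hence $q(\sigma_\theta(t))\leq C(a^2+\delta^2e^{4t})$ for $\theta\in\{0,\delta\}$. Since $a^2T=1$ and $\delta e^{2T}=1$, the integral of this bound over $[0,T]$ is at most $C$. By \eqref{damping},
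$$ce^{-2t}\leq j_v(t)j_w(t)\leq e^{-2t}\qquad(0\leq t\leq T).$$
Inserting this and \eqref{gain} into \eqref{wronskian}, we get
$$u(w)-u(v)\geq ca\delta\int_0^T\beta(t)^2e^{-2t}\sinh2t\,dt-C\big(a^2\delta T+a\delta^2e^{2T}\big)-\delta.$$
The function $\beta(t)^2$ is periodic and not identically zero, so the integral is at least $cT$ for large $T$. The remaining terms are $O(\delta)$. Since $aT=\sqrt T$, we conclude that
$$u(w)-u(v)\geq\delta\big(c\sqrt T-C\big).$$
As $2T=\log(1/\delta)$, this proves Claim 2.

\medskip
\noindent\emph{End of the proof.}
Since $\omega=o(\omega_0)$, we can choose each $a_k\leq\min\{a_k^*,1/k\}$ so small that $\mu_k\omega_0(\delta_k)\geq k\,\omega(\delta_k)$. By Claim 1, the resulting metric $g_q$ satisfies $-4\leq K\leq-1$. By Claim 2,
\begin{equation}\label{final}
\|A(w_k)-A(v_k)\|\geq u(w_k)-u(v_k)\geq k\,\omega(\delta_k),\qquad\delta_k\to0.
\end{equation}
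Thus $E^s$ does not have modulus $\omega$, and by the flip symmetry neither does $E^u$. This proves Theorem \ref{sharp}.

Since $\omega\geq\omega_1$, inequality \eqref{final} and Proposition \ref{interpolation} show that the maps $h_{x,y}$ with $d(x,y)\leq1$ are not uniformly Lipschitz.

Suppose that the weak stable foliation had a $C^1$ atlas. The fibers $S_y\widetilde M$ are transverse to it. By the implicit function theorem, $(v,y)\mapsto X_v(y)$ would be $C^1$ for $y$ near the footpoint of $v$. By compactness of $M$, the maps $h_{x,y}$ would be uniformly Lipschitz for $d(x,y)$ small. Composing boundedly many of them, the same would hold for $d(x,y)\leq1$, which is a contradiction. If the strong stable foliation had a $C^1$ atlas, the same argument would apply with the transversals $\{\varphi_tw:w\in S_y\widetilde M,\ |t|<1\}$. The unstable foliations are the images of the stable ones under the flip. This proves Theorem \ref{holonomy}.
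\end{proof}

\begin{remarks}
(i) The manifolds in Theorem \ref{sharp} are diffeomorphic to closed hyperbolic manifolds. The estimates in Claim 1 hold for all unit bivectors, so even the eigenvalues of the curvature operator of $g_q$ lie in $[-4,-1]$.

(ii) The construction uses cut-off functions. We do not know whether the stable bundle of a real analytic weakly $\frac14$-pinched metric is always Lipschitz.
\end{remarks}

\end{document}
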